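\documentclass{amsart}
\usepackage{amssymb, enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\hh}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\newcommand{\mcf}{\mathcal F}
\newcommand{\mcg}{\mathcal G}
\newcommand{\mch}{\mathcal H}
\newcommand{\mcl}{\mathcal L}
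\newcommand{\mco}{\mathcal O}
\newcommand{\mcv}{\mathcal V}
\newcommand{\mcw}{\mathcal W}

\begin{document}

\title[Absolute integral closures]{Absolute integral closures of \\ local rings of dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The absolute integral closure of a complete local domain of dimension two is shown to be coherent precisely when the residue field is algebraic over a finite field, in mixed as well as in equal characteristic. This settles the cases left by work of Aberbach and Hochster, Asgharzadeh, and Patankar. As applications, for two-dimensional rings of positive characteristic with such residue fields, tight closure equals plus closure and Hilbert--Kunz multiplicities are rational. No grading is assumed.
\end{abstract}


\maketitle

\section{Introduction}
This paper determines when the absolute integral closure of a complete local domain of dimension two is \emph{coherent}, meaning that its finitely generated ideals are finitely presented. Given a domain $R$, we write $R^+$ for its integral closure in an algebraic closure of its fraction field. A \emph{finite extension} of $R$ is a module-finite $R$-subalgebra of $R^+$. A field is \emph{locally finite} if it is algebraic over a finite field.

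\begin{theorem}
\label{ithm:coherent}
Let $(R,\fm,k)$ be a complete local domain of dimension two. The ring $R^+$ is coherent if and only if $k$ is locally finite.
\end{theorem}

For a complete local domain of dimension at most one, $R^+$ is a valuation ring and so is coherent. In dimension three and higher it is not coherent, by work of Aberbach and Hochster~\cite{AH}, Asgharzadeh~\cite{As}, and Patankar~\cite{Pa}. In dimension two and equal characteristic, the necessity of the condition on $k$ goes back to \cite{AH,Pa}. To our knowledge its sufficiency was open in every characteristic. We deduce it from the following result, in which $U_R$ denotes the punctured spectrum $\spec R\setminus\{\fm\}$.

\begin{theorem}
\label{ithm:bundles}
Let $R$ be a complete local domain of dimension two with locally finite residue field. Each vector bundle on $U_R$ becomes trivial on $U_T$ for some finite extension $T$ of $R$.
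\end{theorem}

One ingredient is the method by which Iyengar, Ma, and Walker~\cite{IMW} construct Ulrich modules. In dimension two, a module can be studied through a bundle on the exceptional curve of a blowup, and that bundle can be carried back to the blowup one infinitesimal neighborhood at a time. We use this in both directions. Extending a line bundle of infinite order from the exceptional curve produces the obstruction to coherence. Extending isomorphisms shows that, in characteristic $p$ and with finite residue field, $U_R$ carries only finitely many bundles of each rank. Frobenius pullback is then eventually periodic, and a theorem of Lange and Stuhler~\cite{LS} supplies $T$. This last step follows Brenner's treatment~\cite{Br1} of graded rings, which is the closest precedent for Theorem~\ref{ithm:bundles}.

In mixed characteristic there is no Frobenius. There we enlarge $R$ until it is \'etale over a power series ring away from $p$. Tilting then gives an extension of $R$ that is coherent modulo $p$, and we prove that coherence lifts.

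Completeness is not essential for the positive results: for instance, $\mathbb Z[x]^+$ is coherent; see Theorem~\ref{thm:global}. In positive characteristic there are two further consequences.

\begin{theorem}
\label{ithm:applications}
Let $R$ be a local ring of dimension two and characteristic $p>0$, with locally finite residue field.
\begin{enumerate}[\quad\rm(1)]
\item If $R$ is an excellent domain, the tight closure of each ideal $I$ is $IR^+\cap R$.
\item The Hilbert--Kunz multiplicity of each $\fm$-primary ideal is rational.
\end{enumerate}
\end{theorem}

Part (1) was known for parameter ideals, by Smith~\cite{Sm}, and in the graded case, by Brenner~\cite{Br1}. It fails over other residue fields, by Brenner and Monsky~\cite{BM}. Part (2) was known in the graded case, by Brenner~\cite{Br2} and Trivedi~\cite{Tr}, and for hypersurfaces $z^D=f(x,y)$ over finite fields, by Monsky and Teixeira~\cite{MT}. We do not decide whether (2) holds over all fields.

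\section{Bundles on the exceptional curve}
\label{se:curve}
This section contains the geometric input. Throughout, $(R,\fm,k)$ is a complete normal local domain of dimension two. Thus $U_R$ is regular of dimension one, and taking global sections identifies vector bundles on $U_R$ with maximal Cohen--Macaulay $R$-modules. The group $\pic U_R$ is the divisor class group of $R$.

\subsection*{Resolutions}
By Lipman~\cite{Li2} there is a proper map $\pi\colon Y\to\spec R$, with $Y$ regular, that is an isomorphism over $U_R$ and whose reduced closed fiber $E$ is a curve. Let $E_1,\dots,E_l$ be the components of $E$. The matrix $(E_i\cdot E_j)$ is negative definite~\cite[\S14]{Li1}, so we can fix an effective divisor $Z$ supported on $E$ with $Z\cdot E_i<0$ for all $i$. Then $\mco_Z(-Z)$ is ample. Since the fibers of $\pi$ have dimension at most one, $\hh^2(Y,-)$ vanishes on coherent sheaves.

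\subsection*{Extensions}
The next result is \cite[Corollary~2.6]{IMW}.

\begin{proposition}
\label{pr:extend}
Over a complete local ring of dimension two, each vector bundle on the closed fiber of the blowup of the maximal ideal is the restriction of a vector bundle on the blowup. \qed
\end{proposition}

We also need its counterpart for isomorphisms.

\begin{lemma}
\label{le:unique}
Let $\mcf$ and $\mcg$ be vector bundles on $Y$ and set $\mch=\mcf^\vee\otimes\mcg$. Let $s\ge1$ be such that $\hh^1(Z,\mch(-nZ)|_Z)=0$ for all $n\ge s$. If $\mcf|_{sZ}\cong\mcg|_{sZ}$, then $\mcf\cong\mcg$.
\end{lemma}

\begin{proof}
By the exact sequences
\[
0\longrightarrow \mch(-nZ)|_Z\longrightarrow \mch|_{(n+1)Z}\longrightarrow \mch|_{nZ}\longrightarrow 0\,,
\]
the given isomorphism extends to a compatible family of sections of $\mch|_{nZ}$ for $n\ge s$. As $R$ is complete, the theorem on formal functions shows that this family comes from a map $\mcf\to\mcg$. The locus where that map is not an isomorphism is closed and misses $E$, so it is empty.
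\end{proof}

\subsection*{Finiteness}
The bundles $\mcf$ in the proof below are the full sheaves of Kahn~\cite{Ka}. The statement can also be obtained from the reduction theorems in \cite[Chapter~6]{Yo}.

\begin{proposition}
\label{pr:finite}
Suppose $R$ has characteristic $p>0$ and $k$ is finite. For each $r$, there are only finitely many isomorphism classes of vector bundles of rank $r$ on $U_R$.
\end{proposition}

\begin{proof}
Let $\mcv$ be such a bundle and set $M=\Gamma(U_R,\mcv)$. Being maximal Cohen--Macaulay of rank $r$, the module $M$ can be generated by $m=r\cdot e(R)$ elements~\cite[\S3]{Ul}. Let $\mcf$ be the double dual of $\pi^*M$. It is a vector bundle on $Y$ restricting to $\mcv$, and the generators of $M$ give a map
\[
\sigma\colon \mco_Y^m\longrightarrow\mcf
\]
that is surjective away from finitely many closed points. It suffices to prove that the bundles $\mcf$ so obtained fall into finitely many isomorphism classes.

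We first bound their degrees. Since $\hh^2(Y,-)=0$ and the cokernel of $\sigma$ has finite support, $\hh^1(Y,\mcf)$ is a quotient of $\hh^1(Y,\mco_Y)^m$, which has finite length. Next, the inclusions
\[
M\subseteq \hh^0(Y,\mcf)\subseteq\hh^0(Y,\mcf(E_i))\subseteq\Gamma(U_R,\mcv)=M
\]
are all equalities, so $\hh^0(E_i,\mcf(E_i)|_{E_i})$ embeds in $\hh^1(Y,\mcf)$. By Riemann--Roch on $E_i$, the degree of $\mcf|_{E_i}$ is bounded above independently of $\mcv$. It is nonnegative because $\mcf|_{E_i}$ is generically generated by global sections.

Now fix $n\ge1$ and view $nZ$ as a projective scheme over the coefficient field $k$. The transpose of $\sigma$ restricts to a map $\mcf^\vee|_{nZ}\to\mco_{nZ}^m$. It is injective at the generic points, hence injective, for $nZ$ has no embedded points. The Hilbert polynomial of its source is determined by $r$ and the degrees above, so only finitely many polynomials occur. The corresponding Quot schemes are of finite type over the finite field $k$ and have finitely many $k$-points. Hence, for each $n$, there are finitely many possibilities for $\mcf|_{nZ}$.

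Taking $n=1$ and applying Serre vanishing, we get a single integer $s$ that satisfies the hypothesis of Lemma~\ref{le:unique} for any two of our bundles. So $\mcf$ is determined by $\mcf|_{sZ}$, for which there are finitely many possibilities.
\end{proof}

\subsection*{Class groups}
The following fact is well known; see \cite{Go}. Here $R$ may have mixed characteristic.

\begin{lemma}
\label{le:torsion}
If $k$ is locally finite, the group $\pic U_R$ is torsion.
\end{lemma}

\begin{proof}
A line bundle on $U_R$ extends to a line bundle $\mcl$ on $Y$. By negative definiteness, after taking a power and twisting by a divisor supported on $E$, we can assume $\mcl$ has degree zero on each $E_i$. The pair $(E,\mcl|_E)$ is defined over a finite field, so $\mcl|_E$ has finite order.

Choose $s$ with $\hh^1(Z,\mco_Z(-nZ))=0$ for $n\ge s$. The characteristic $p$ of $k$ is nilpotent on $sZ$, as is the ideal of $E$, so a power of $p$ kills the kernel of $\pic(sZ)\to\pic E$. Thus some $\mcl^j$, with $j\ge 1$, is trivial on $sZ$. By Lemma~\ref{le:unique} it is trivial on $Y$.
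\end{proof}

\begin{example}
\label{ex:cusp}
Let $A$ be a complete regular local ring with maximal ideal $(a,b)$, whose residue field $k$ is \emph{not} locally finite. Set
\[
S=A[z]/(g)\quad\text{where}\quad g=z^3+abz+a^3+b^4\,.
\]
We claim that $S$ is a normal local domain and that $\pic U_S$ is not torsion.

The associated graded ring of $S$ is $k[a,b,z]/(z^3+abz+a^3)$. This is a domain, and hence so is $S$. The closed fiber $C$ of the blowup $Y$ of the maximal ideal is therefore an integral plane cubic. Its only singular point is a node at $[0:1:0]$, with both branches defined over $k$. As $C$ is a Cartier divisor, $Y$ is regular at the smooth points of $C$. At the node, $Y$ is cut out of a regular local ring with parameters $a_1=a/b$, $b$, $z_1=z/b$ by the element $z_1^3+a_1z_1+a_1^3+b$, so it is regular there too. Thus $U_S$ is regular, and the hypersurface $S$ is normal.

The group of line bundles of degree zero on $C$ is $k^\times$, which has an element of infinite order. By Proposition~\ref{pr:extend}, that element extends to a line bundle $\mcl$ on $Y$. Suppose $\mcl^n$ is trivial on $U_S$ for some $n\ge1$. Then $\mcl^n\cong\mco_Y(jC)$ for some $j$, and comparing degrees on $C$ gives $j=0$. So $\mcl^n|_C$ is trivial, a contradiction.
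\end{example}

\section{Coherence and bundles}
\label{se:coherence}
In this section we translate between coherence and triviality of bundles. Recall that a ring is coherent if and only if the kernel of each map of finite free modules is finitely generated. We refer to \cite[Chapter~2]{Gl} for basic facts on coherent rings and modules.

\subsection*{Kernels}
Let $T$ be an excellent normal local domain of dimension two, and let $\alpha\colon T^n\to T^m$ be a linear map. Let $N$ be the cokernel of the transpose of $\alpha$, modulo torsion. It is locally free on $U_T$, and we write $\mcv_\alpha$ for the dual bundle. Every vector bundle on $U_T$ has this form.

Given a $T$-algebra $C$, set $\alpha_C=C\otimes_T\alpha$ and write $U_C$ for the inverse image of $U_T$ in $\spec C$. Suppose $C$ is torsion-free over $T$ and that some system of parameters of $T$ is a regular sequence on $C$. The first condition gives $\ker\alpha_C=\Hom_T(N,C)$, and the second gives $\Gamma(U_C,\mco)=C$. Therefore
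\begin{equation}
\label{eq:kernel}
\ker\alpha_C=\Hom_T(N,C)=\Gamma(U_C,\mcv_\alpha|_{U_C})\,.
\end{equation}
This applies when $C$ is a normal domain that is an integral extension of $T$, or the localization of one at a maximal ideal, since normal noetherian domains of dimension two are Cohen--Macaulay.

\subsection*{Integral extensions}
For the rest of the section, $A$ is a complete local domain of dimension two and $B$ is a normal domain that is an integral extension of $A$. A \emph{level} of $B$ is a normal module-finite $A$-subalgebra. The levels are complete local rings, and $B$ is their directed union.

We say $B$ \emph{trivializes bundles} if, for each level $T$, each vector bundle on $U_T$ becomes trivial on $U_B$. As $U_B$ is the inverse limit of the punctured spectra of the levels, such a bundle is then already trivial on $U_{T'}$ for some level $T'\supseteq T$.

The use of Tor in the next proof follows \cite{AH}.

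\begin{lemma}
\label{le:criterion}
With $B$ as above, the following statements hold.
\begin{enumerate}[\quad\rm(1)]
\item If $B$ trivializes bundles, then $B$ is coherent.
\item Suppose the maximal ideal $\fm_B$ is an ascending union of ideals $(a_i,b_i)B$, where each $a_i,b_i$ is a system of parameters of some level. If $B$ is coherent, then $B$ trivializes bundles.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A map of finite free $B$-modules is defined over some level. By \eqref{eq:kernel} its kernel is free of finite rank.

(2) Let $\alpha$ be a matrix over a level and set $K=\ker\alpha_B\subseteq B^n$. By coherence, $K$ is finitely presented. Since $B^n/K$ is torsion-free, $K/a_iK$ embeds in $(B/a_iB)^n$. So the sequence $a_i,b_i$, which is regular on $B$, is regular on $K$. Hence
\[
\Tor_1^B(B/\fm_B,K)=\varinjlim_i \Tor_1^B(B/(a_i,b_i)B,K)=0\,,
\]
and $K$ is free. The scheme $U_B$ is quasi-affine, so by \eqref{eq:kernel} the bundle $\mcv_\alpha|_{U_B}$ is the sheaf associated to $K$. It is therefore trivial.
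\end{proof}

The next lemma is what allows us to change characteristic.

\begin{lemma}
\label{le:lift}
Let $\varpi$ be a nonzero element of the maximal ideal of $A$. If the ring $B/\varpi B$ is coherent, then so is $B$.
\end{lemma}

\begin{proof}
Let $\alpha\colon T^n\to T^m$ be a matrix over a level $T$; we verify that $K=\ker\alpha_B$ is finitely generated. By \eqref{eq:kernel} we can replace $\alpha$ by the transpose of a presentation matrix of the torsion-free module $N$. Over the Dedekind domain $T[1/\varpi]$ the module $N$ becomes projective, so the kernel and the image of $\alpha$ become direct summands. Clearing denominators, we get a map $\gamma\colon T^m\to T^n$ and an integer $c\ge1$ with
\[
\alpha\gamma\alpha=\varpi^c\alpha\,.
\]

The $B$-module $B/\varpi B$ is coherent, and hence so is its iterated extension $B/\varpi^cB$. Thus the kernel of $\alpha_B$ modulo $\varpi^c$ is finitely generated, and so is
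\[
L=\{v\in B^n\mid \alpha(v)\in\varpi^cB^m\}\,.
\]
The linear map $v\mapsto v-\gamma(\varpi^{-c}\alpha(v))$ sends $L$ to $K$, by the displayed identity, and it is the identity on $K\subseteq L$. So $K$ is a quotient of $L$.
\end{proof}

\section{Rings of positive characteristic}
\label{se:charp}
In this section we prove Theorem~\ref{ithm:bundles} in characteristic $p$, keeping track of the kind of extension that is needed. The letter $q$ always denotes a power of $p$, and $F$ is the Frobenius map.

\begin{theorem}
\label{thm:charp}
Let $R$ be a complete normal local domain of dimension two and characteristic $p>0$, with locally finite residue field $k$. Let $\mcv$ be a vector bundle on $U_R$. There exist $q$ and a normal finite extension $T$ of $R^{1/q}$ such that $U_T\to U_{R^{1/q}}$ is \'etale and $\mcv$ is trivial on $U_T$.
\end{theorem}

\begin{proof}
We first descend to a finite field. Since $k$ is perfect and $R$ is an isolated singularity, $R$ is the completion of a finitely generated $k$-algebra at a $k$-rational point, by Artin~\cite[Theorem~3.8]{Ar}. By Elkik~\cite[Th\'eor\`eme~3]{El}, a finitely generated $R$-module that is locally free on $U_R$ comes from the henselization at that point. Passing to an \'etale neighborhood, we can assume it comes from the algebra itself. The algebra, the point, and the module are defined over a finite subfield $k_0$ of $k$.

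Completing, we get a flat local map $R_0\to R$ with $\fm_0R=\fm$, where $(R_0,\fm_0,k_0)$ is complete, and a coherent sheaf $\mcv_0$ on $U_{R_0}$ that pulls back to $\mcv$. By faithful flatness, $R_0$ is a normal domain of dimension two and $\mcv_0$ is a vector bundle.

By Proposition~\ref{pr:finite}, two of the bundles $F^{e*}\mcv_0$, for $e\ge0$, are isomorphic. Thus for some $e\ge 0$ and $n\ge1$, the bundle $\mcw=F^{e*}\mcv$ admits an isomorphism $F^{n*}\mcw\cong\mcw$. By \cite[Satz~1.4]{LS}, such a bundle is trivialized by a finite \'etale cover. Indeed, the scheme of frames of $\mcw$ fixed by the isomorphism is locally a pullback of Lang's isogeny of $\mathrm{GL}_r$, where $r=\rank\mcw$.

Set $q=p^e$ and identify $F^e$ with the finite map $U_{R^{1/q}}\to U_R$. Take for $T$ the normalization of $R^{1/q}$ in a connected component of the cover.
\end{proof}

\begin{corollary}
\label{co:charp}
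Let $k$ be a locally finite field and $B'$ a perfect normal domain that is an integral extension of $k[[t,x]]$. If every finite \'etale cover of $\spec B'[1/t]$ has a section, then $B'$ is coherent.
\end{corollary}

\begin{proof}
Let $R$ be a level of $B'$ and $\mcv$ a bundle on $U_R$. Take $q$ and $T$ as in Theorem~\ref{thm:charp}. As $B'$ is perfect, it contains $R^{1/q}$. The algebra $T[1/t]$ is finite \'etale over $R^{1/q}[1/t]$, so the hypothesis yields a map of $R^{1/q}$-algebras $T\to B'[1/t]$. Its image lies in $B'$, by normality. Hence $\mcv$ is trivial on $U_{B'}$, and Lemma~\ref{le:criterion}(1) applies.
\end{proof}

\section{Rings of mixed characteristic}
\label{se:mixed}
In this section we complete the proof of Theorem~\ref{ithm:bundles}. Throughout, $k$ is a locally finite field of characteristic $p$ and $W$ is its ring of Witt vectors.

\subsection*{An \'etale coordinate}
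Let $S$ be a normal finite extension of a power series ring $W[[y]]$. We write $\Omega_S$ for its module of continuous differentials over $W$, which is finitely generated. Three properties of it will be used.

First, $\Omega_S[1/p]$ is an invertible module over the Dedekind domain $S[1/p]$. Indeed, it has rank one, and it is locally cyclic because the residue fields at maximal ideals of $S[1/p]$ are finite separable over $W[1/p]$. Second, the formation of $\Omega_S[1/p]$ commutes with normal finite extensions of $S$ that become \'etale on inverting $p$. Third, when $p,x$ is a system of parameters, $S$ is finite over $W[[x]]$ with module of relative differentials $\Omega_S/S\,dx$.

The last step of the next proof is a device used by Kedlaya~\cite{Ke} and Achinger~\cite{Ac} to construct finite \'etale maps to affine spaces.

\begin{lemma}
\label{le:coordinate}
Let $R$ be a complete normal local domain of dimension two and characteristic zero, with residue field $k$. There exist a normal finite extension $S$ of $R$ and a system of parameters $p,x$ of $S$ such that $S[1/p]$ is finite \'etale over $W[[x]][1/p]$.
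\end{lemma}

\begin{proof}
Choose a system of parameters $p,y$ of $R$. The Picard group of $R[1/p]$ is a quotient of $\pic U_R$, so $\Omega_R[1/p]$ has finite order, by Lemma~\ref{le:torsion}. The associated cyclic cover of $R[1/p]$ is finite \'etale and trivializes this module. Let $T$ be the normalization of $R$ in a component of that cover. Then $\Omega_T[1/p]$ is free of rank one, and we can take its generator to be of the form
\[
\omega=\sum_i f_i\,dg_i\quad\text{with $f_i,g_i\in T$.}
\]
Define a derivation $D$ of $T[1/p]$ by $dh=D(h)\omega$, so that $\sum f_iD(g_i)=1$. As $\Omega_T$ is finitely generated, there is an $n\ge1$ with $p^{n}D(T)\subseteq pT$.

Choose $y_i\in T^+$ satisfying
\[
y_i^{p^{2n}}+p^ny_i=g_i\,,
\]
and let $S$ be the normalization of the ring obtained by adjoining the $y_i$ to $T$. The derivative of the $i$th equation is $p^nu_i$, where $u_i=1+p^ny_i^{p^{2n}-1}$ is a unit in every finite $T$-algebra containing $y_i$. Hence $S[1/p]$ is \'etale over $T[1/p]$. So $\omega$ generates $\Omega_S[1/p]$, the derivation $D$ extends to $S[1/p]$, and $p^nD(y_i)=u_i^{-1}D(g_i)$.

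For $z=p^n\sum f_iy_i$ we get
\[
D(z)=1+\sum_i f_i(u_i^{-1}-1)D(g_i)+p^n\sum_i y_iD(f_i)\ \in\ 1+pS\,.
\]
Set $x=y^{p^{n+1}}+pz$. Then $p,x$ is a system of parameters of $S$, and
\[
D(x)=p\,\big(D(z)+y^{p^{n+1}-1}\,p^nD(y)\big)\ \in\ p\,(1+pS)\,.
\]
Thus $dx$ generates $\Omega_S[1/p]$, so $S[1/p]$ is unramified over the Dedekind domain $W[[x]][1/p]$. It is also torsion-free, hence flat, over that ring.
\end{proof}

\subsection*{Tilting}
Set $A=W[[x]]$ and $A'=k[[t,x]]$. Choose compatible roots of $p$ and $x$ in $A^+$, and set
\[
A_\infty=\bigcup_q A[p^{1/q},x^{1/q}]\quad\text{and}\quad A'_\infty=\bigcup_q k[[t^{1/q},x^{1/q}]]\,.
\]
These are unions of complete regular local rings. Sending $p^{1/q}$ to $t^{1/q}$ and $x^{1/q}$ to $x^{1/q}$ gives an isomorphism
\begin{equation}
\label{eq:base}
A_\infty/pA_\infty\cong A'_\infty/tA'_\infty\,.
\end{equation}
It follows that the $p$-adic completion of $A_\infty$ is perfectoid, and that its tilt is the $t$-adic completion of $A'_\infty$.

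Let $(P,\varpi)$ be either $(A_\infty,p)$ or $(A'_\infty,t)$, and let $\widehat P$ be the $\varpi$-adic completion of $P$. For a finite \'etale algebra $Q$ over $P[1/\varpi]$, respectively $\widehat P[1/\varpi]$, write $O_Q$ for the integral closure in $Q$ of $P$, respectively $\widehat P$. We need three standard facts.

\begin{enumerate}[\quad\rm(a)]
\item The functor $Q\mapsto\widehat Q=\widehat P\otimes_PQ$ is an equivalence from finite \'etale $P[1/\varpi]$-algebras to finite \'etale $\widehat P[1/\varpi]$-algebras. This holds because $P$ is henselian along $\varpi$; see \cite[Proposition~5.4.53]{GR}.
\item The ring $\widehat P$ is integrally closed in $\widehat P[1/\varpi]$, and for $Q$ as in (a) the map $O_Q/\varpi O_Q\to O_{\widehat Q}/\varpi O_{\widehat Q}$ is bijective.
\item Tilting is an equivalence $Q\mapsto Q^\flat$ from finite \'etale $\widehat{A}_\infty[1/p]$-algebras to finite \'etale $\widehat{A'}_\infty[1/t]$-algebras, and there are natural isomorphisms $O_Q/pO_Q\cong O_{Q^\flat}/tO_{Q^\flat}$ extending \eqref{eq:base}. See Scholze~\cite[Lemma~6.2, Theorems~7.9 and 7.12]{Sc}.
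\end{enumerate}

Here is a proof of (b). Let $\Lambda$ be the image of $\widehat P\otimes_PO_Q$ in $\widehat Q$. The tensor product agrees with $O_Q$ modulo each power of $\varpi$. Since $O_Q$ has no $\varpi$-torsion, the same is true of $\Lambda$. Hence $Q/O_Q\cong\widehat Q/\Lambda$, and it remains to check that $\Lambda$ is integrally closed in $\widehat Q$.

Let $f\in\widehat Q$ be integral over $\Lambda$. Subtracting an element of $\Lambda$, we can assume $f$ comes from $Q$. Approximating the coefficients of an integral equation by elements of $O_Q$ gives a monic $h\in O_Q[X]$ such that $h(f)$ maps into $\Lambda$. Then $h(f)$ is in $O_Q$, and hence so is $f$. The first claim in (b) is the case $Q=P[1/\varpi]$.

\begin{proposition}
\label{pr:tilt}
Let $\mathcal Q$ be the directed set of finite \'etale $A_\infty[1/p]$-subalgebras of $A^+[1/p]$, and set $B=\bigcup_{Q\in\mathcal Q}O_Q$. Then $B$ is a normal domain that trivializes bundles.
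\end{proposition}

\begin{proof}
Each $Q$ in $\mathcal Q$ is a normal domain, and hence so is $B$. Combining (a), (b), and (c) gives an equivalence $\Phi$ from finite \'etale $A_\infty[1/p]$-algebras to finite \'etale $A'_\infty[1/t]$-algebras, with natural isomorphisms $O_Q/pO_Q\cong O_{\Phi Q}/tO_{\Phi Q}$. Setting $B'=\varinjlim_{Q\in\mathcal Q}O_{\Phi Q}$, we obtain an isomorphism
\begin{equation}
\label{eq:tilt}
B/pB\cong B'/tB'
\end{equation}
extending \eqref{eq:base}.

We verify that Corollary~\ref{co:charp} applies to $B'$. For $Q\in\mathcal Q$, the algebra $\Phi Q$ is connected and finite \'etale over the perfect normal domain $A'_\infty[1/t]$, so it is a perfect normal domain. Thus $B'$ is a perfect normal domain that is an integral extension of $A'$. A finite \'etale cover of $\spec B'[1/t]$ is defined over some $\Phi Q$, so it comes from a nonzero finite \'etale $Q$-algebra $Q_1$. There is a map of $Q$-algebras $Q_1\to A^+[1/p]$, and its image belongs to $\mathcal Q$. Applying $\Phi$ gives a section of the cover.

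Therefore $B'$ is coherent, and hence so is $B'/tB'$. By \eqref{eq:tilt} and Lemma~\ref{le:lift}, the ring $B$ is coherent.

Finally, if $f$ is in the maximal ideal of $B'$, then $f^q\in(t,x)B'$ for some $q$, so that $f\in(t^{1/q},x^{1/q})B'$. It follows from \eqref{eq:tilt} that $\fm_B=\bigcup_q(p^{1/q},x^{1/q})B$. Now apply Lemma~\ref{le:criterion}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:bundles}]
Passing to the normalization, we can assume $R$ is normal. In characteristic $p$, apply Theorem~\ref{thm:charp}. In characteristic zero, take $S$ and $x$ as in Lemma~\ref{le:coordinate} and identify $S^+$ with $A^+$. The compositum of $S[1/p]$ and $A_\infty[1/p]$ is a factor of their tensor product over $A$, so it belongs to $\mathcal Q$. Thus $S$ is a level of the ring $B$ in Proposition~\ref{pr:tilt}. The given bundle therefore becomes trivial on $U_T$ for some level $T\supseteq S$.
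\end{proof}

\section{Other residue fields}
\label{se:converse}
In this section we finish the proof of Theorem~\ref{ithm:coherent}. The argument uses an observation from \cite{AH}: a finitely generated proper ideal of $R^+$ cannot contain elements of arbitrarily small value.

\begin{proof}[Proof of Theorem~\ref{ithm:coherent}]
If $k$ is locally finite, Theorem~\ref{ithm:bundles}, applied to each level, shows that $R^+$ trivializes bundles. So $R^+$ is coherent, by Lemma~\ref{le:criterion}(1).

Suppose $k$ is not locally finite. By Cohen's structure theorem, $R$ is finite over a complete regular local ring $A$ with residue field $k$. Let $S=A[z]/(g)$ be the ring in Example~\ref{ex:cusp}, so that $R^+\cong S^+$. Assuming $S^+$ is coherent, we prove that the class of each divisorial ideal $I$ of $S$ is torsion. This contradicts Example~\ref{ex:cusp}.

The element $c=g'(z)=3z^2+ab$ of $S$ is nonzero. We claim that
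\begin{equation}
\label{eq:trace}
c\in H\cdot H^{-1}\quad\text{for every divisorial fractional ideal $H$ of $S$.}
\end{equation}
Indeed, $H$ is free over $A$, so $S\otimes_AH$ is free over $S$. Let $\delta\in S\otimes_AS$ be the image of the polynomial $(g(X_1)-g(X_2))/(X_1-X_2)$. It is annihilated by $z\otimes1-1\otimes z$, so the map $H\to S\otimes_AH$ given by $u\mapsto\delta\cdot(1\otimes u)$ is $S$-linear. Its composite with the multiplication map to $H$ is multiplication by $c$. Thus multiplication by $c$ on $H$ factors through a free module, which gives \eqref{eq:trace}.

Taking colons in the fraction field of $S^+$, set
\[
J_1=(S^+:I)\quad\text{and}\quad J_2=(S^+:I^{-1})\,.
\]
Each is a finite intersection of principal fractional ideals, so is finitely generated, by coherence. Since $II^{-1}$ lies in no prime of height one, normality gives $J_1J_2\subseteq S^+$.

Fix a real valuation $v$ that is nonnegative on $S^+$ and positive on its maximal ideal. Given $n\ge1$, apply \eqref{eq:trace} to the $n$th symbolic power $H$ of $I$. This gives $f\in H^{-1}$ and $h\in H$ with $v(fh)\le v(c)$. Since $(f^{1/n}u)^n=fu^n$ is in $S$ for $u\in I$, we have $f^{1/n}\in J_1$. Likewise $h^{1/n}\in J_2$. So $J_1J_2$ contains an element of value at most $v(c)/n$, for each $n$. Being finitely generated, it must be the unit ideal.

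As $S^+$ is local, there is then an $f\in J_1$ with $f^{-1}\in J_2$. On a normal finite extension $T$ of $S$ whose fraction field contains $f$, the pullback of the divisor of $I$ is the divisor of $f^{-1}$. Taking norms, we see that $\rank_S T$ kills the class of $I$.
\end{proof}

\section{Closure operations and multiplicities}
\label{se:applications}
In this section we apply the preceding results to tight closure, big Cohen--Macaulay algebras, and Hilbert--Kunz theory. Let $R$ be a noetherian domain of characteristic $p$. An element $u$ is in the \emph{tight closure} $I^*$ of an ideal $I$ if there is a nonzero $c\in R$ with $cu^q\in I^{[q]}$ for all $q$. One always has $IR^+\cap R\subseteq I^*$; see \cite{Sm}. The link to coherence is due to Aberbach and Hochster~\cite{AH}, and we include its short proof.

\begin{lemma}
\label{le:tight}
If $R^+$ is coherent, then $I^*=IR^+\cap R$ for each ideal $I$ of $R$.
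\end{lemma}

\begin{proof}
Let $u$ and $c$ be as above. The ideal $J=(IR^+:_{R^+}u)$ is finitely generated and contains $c^{1/q}$ for all $q$. Suppose it is proper. Its generators lie in a prime ideal of some finite extension of $R$. Choose a discrete valuation centered on that prime and extend it to $R^+$. The values on $J$ are then bounded below by a positive number, a contradiction.
\end{proof}

The next result holds also in mixed characteristic. By a \emph{big Cohen--Macaulay $R^+$-algebra} we mean an $R^+$-algebra on which each system of parameters of each finite extension of $R$ is a regular sequence.

\begin{corollary}
Let $R$ be as in Theorem~\ref{ithm:bundles}. Each big Cohen--Macaulay $R^+$-algebra $C$ is faithfully flat over $R^+$. In particular, $IC\cap R=IR^+\cap R$ for each ideal $I$ of $R$.
\end{corollary}

\begin{proof}
Given a matrix $\alpha$ over $R^+$, choose a level $T$ over which $\alpha$ is defined and $\mcv_\alpha$ is trivial. By \eqref{eq:kernel}, a basis of $\ker\alpha$ over $T$ is a basis of both $\ker\alpha_{R^+}$ and $\ker\alpha_C$. So $C$ is flat over $R^+$, by the equational criterion. It is faithfully flat because $\fm_TC\ne C$ for each level $T$.
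\end{proof}

For a local ring $R$ of dimension two and characteristic $p$, the \emph{Hilbert--Kunz multiplicity} of an $\fm$-primary ideal $I$ is
\[
\ehk(I)=\lim_{q\to\infty}\frac{\length_R(R/I^{[q]})}{q^2}\,.
\]

\begin{theorem}
\label{thm:HK}
Let $R$ be a complete local domain of dimension two and characteristic $p>0$, with locally finite residue field. For each $\fm$-primary ideal $I$, there is a normal finite extension $T$ of $R$ such that $T/IT$ has finite projective dimension over $T$ and
\[
\ehk(I)=\frac{\length_R(T/IT)}{\rank_RT}\,.
\]
\end{theorem}

\begin{proof}
Let $\alpha$ be a row of generators of $I$. By Theorem~\ref{ithm:bundles} and \eqref{eq:kernel}, there is a normal finite extension $T$ with $\ker\alpha_T$ free. So $T/IT$ has a free resolution $G$ of length two. By the acyclicity lemma, $F^{e*}G$ resolves $T/I^{[q]}T$, where $q=p^e$. Thus $\ehk(IT)$ is the Dutta multiplicity of $G$.

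Over a complete equidimensional local ring of dimension two, the Dutta multiplicity of a finite free complex with finite length homology equals its Euler characteristic; see \cite[Proposition~3.7]{Ku} and \cite[Section~6]{IMW}. Hence $\ehk(IT)=\length_T(T/IT)$. Multiplying by the degree of the residue field extension gives
\[
\length_R(T/IT)=\lim_{q\to\infty}\frac{\length_R(T/I^{[q]}T)}{q^2}=\rank_RT\cdot\ehk(I)\,.\qedhere
\]
\end{proof}

\section{The non-complete case}
\label{se:global}
In this section we remove the hypotheses that $R$ is complete and local. The result below covers all two-dimensional domains that are finitely generated over $\mathbb Z$ or over a locally finite field.

\begin{theorem}
\label{thm:global}
Let $R$ be an excellent domain of dimension two such that $R/\fm$ is locally finite for each maximal ideal $\fm$ of height two. Then $R^+$ is coherent, and each finitely presented $R^+$-module has projective dimension at most two.
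\end{theorem}

\begin{proof}
It suffices to prove that the kernel of each matrix $\alpha$ over $R^+$ is finitely generated and projective. The hypotheses pass to finite extensions, so we can assume $R$ is normal and $\alpha$ is defined over $R$. Let $N$ be the cokernel of the transpose of $\alpha$, modulo torsion. It is locally free away from a finite set $\Sigma$ of maximal ideals of height two.

Fix $\fm\in\Sigma$ and let $\mcv$ be the bundle $\mcv_\alpha$ on $U_{R_\fm}$. Choose a prime $\fq$ of $R^+$ over $\fm$ and set $C=(R^+)_\fq$. This ring is normal with algebraically closed fraction field, so it is henselian and each finite surjection onto $\spec C$ has a section. We claim that $\mcv$ is trivial on $U_C$.

The completion $\widehat R$ of $R_\fm$ is a normal domain. By Theorem~\ref{ithm:bundles}, there is a finite surjection $X\to\spec\widehat R$ and a trivialization of $\mcv$ on the inverse image of $U_{R_\fm}$ in $X$. By Popescu's theorem~\cite{Po}, $\widehat R$ is a filtered colimit of smooth $R_\fm$-algebras. The finite surjection and the trivialization descend to one of these, say $D$; see \cite[\S8]{EGA}. The map $D\to R/\fm\subseteq C/\fq C$ lifts to a map of $R$-algebras $D\to C$, since $D$ is smooth and $C$ is henselian. Base change to $C$, followed by a section, proves the claim.

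By the claim, $\mcv$ is trivial on the punctured spectrum of $T_{\fq\cap T}$ for all sufficiently large normal finite extensions $T$ of $R$. Choose one $T$ that works for every $\fm\in\Sigma$, and whose fraction field is a normal extension of that of $R$. The $R$-automorphisms of $T$ act transitively on the primes over $\fm$. So $\mcv$ is trivial on $U_{T_\fn}$ for every prime $\fn$ of $T$ over $\fm$.

We assert that $\ker\alpha_T=\Hom_R(N,T)$ is projective over $T$, and that the map
\[
R^+\otimes_T\ker\alpha_T\longrightarrow\ker\alpha_{R^+}
\]
is bijective. Both assertions are local on $\spec T$. At primes over $\Sigma$ they follow from \eqref{eq:kernel}. At all other primes they hold because $N$ is locally free there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:applications}]
Part (1) follows from Theorem~\ref{thm:global} and Lemma~\ref{le:tight}. For (2) we can assume $R$ is complete. The associativity formula reads
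\[
\ehk(I)=\sum_{\dim R/\fp=2}\length_{R_\fp}(R_\fp)\cdot\ehk\big(I(R/\fp)\big)\,,
\]
and each term on the right is rational, by Theorem~\ref{thm:HK}.
\end{proof}

\end{document}
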